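# Hardness of Random Discrepancy Minimization Beyond Stable and Online Algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two reductions to the problem of finding a low-discrepancy signing of a random $m\times n$ matrix. Both apply to arbitrary polynomial-time algorithms.

The first starts from worst-case lattice problems. An algorithm achieving discrepancy $K$ on Bernoulli, Rademacher or Gaussian matrices finds polynomially approximate shortest independent vectors in every $d$-dimensional lattice, in time $O(K)^d$ and polynomial space. This proves the Altschuler–Niles-Weed conjecture under the space-time hardness conjecture for lattices.

The second starts from a planted problem, continuous LWE with few samples, and works in the proportional regime. Under an exponential hardness hypothesis for that problem, the best discrepancy achievable in polynomial time on Gaussian matrices is $\Theta(\sqrt{m/\log(n/m)})$. In particular, the computational threshold of the symmetric binary perceptron is then $\Theta(\kappa^2\log(1/\kappa))$. Earlier reductions reached only discrepancy $o(1)$.

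## 1. Introduction

Let $W$ be an $m\times n$ matrix with independent entries that are standard Gaussian, Bernoulli$(1/2)$ or Rademacher. A **$(K,p)$-solver** is a randomized algorithm that, with probability at least $p$, returns $x\in\{\pm1\}^n$ with $\|Wx\|_\infty\le K$. The *symmetric binary perceptron* (SBP) is the Gaussian case with $m=\lfloor\alpha n\rfloor$ and $K=\kappa\sqrt n$, for constants $\alpha,\kappa>0$.

### 1.1 Previous work

**Existence.** For small $\kappa$, the SBP is satisfiable up to $\alpha\sim1/\log_2(1/\kappa)$ [APZ, PX, ALS]. Bernoulli matrices have discrepancy at most $1$ with high probability once $n\ge Cm\log m$ [AN]. Altschuler and Niles-Weed conjectured that in this regime no efficient algorithm finds a signing of constant discrepancy [AN, Conjecture 1].

**Algorithms.** The online algorithm of Bansal and Spencer achieves $K=O(\sqrt m)$ [BS]; see [We] for Gaussian entries. This corresponds to $\alpha\asymp\kappa^2$. Wengiel [We] has announced, without proof, an offline bound $O(\sqrt{m/\log(n/m)})$ when $n$ is a fixed power of $m$. He also reports related small-$\kappa$ asymptotics announced by Huang and Sellke.

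**Restricted classes of algorithms.** Gamarnik, Kızıldağ, Perkins and Xu ruled out stable algorithms for $\alpha\gtrsim\kappa^2\log(1/\kappa)$ [GKPX1] and online algorithms for $\alpha\gtrsim\kappa^2$ [GKPX2]. As evidence for the conjecture of [AN], they also ruled out stable algorithms for constant discrepancy, for Gaussian entries and $n=\Theta(m\log m)$ [GKPX2]. Exact thresholds in the proportional regime have since been characterized for online algorithms [FJLN, JL] and Lipschitz algorithms [HSS].

**General algorithms.** Vafa and Vaikuntanathan [VV], and Bogdanov, Rosen, Vafa and Vaikuntanathan [BRVV], gave reductions from worst-case lattice problems. These need $K=o(1)$: the signed sum must be shorter than a single column. They therefore cover neither constant discrepancy nor the proportional regime, where $K\asymp\sqrt m$. The proportional regime is posed as an open problem in [VV]. Matching the overlap gap threshold by a reduction is posed in [BRVV].

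### 1.2 Hardness from worst-case lattices

For a full-rank lattice $L\subset\mathbb R^d$, let $\lambda_d$ be the least $r$ such that $L$ contains $d$ linearly independent vectors of length at most $r$. The problem $\Gamma$-SIVP asks for $d$ linearly independent lattice vectors of length at most $\Gamma\lambda_d$. Running times omit polynomial factors in the input length.

**Theorem 1.** *Fix $A\ge1$ and one of the three ensembles. Let $n,p,K$ be efficiently computable functions of $m$ with $m\le n\le m^A$, $p\ge m^{-A}$ and $1\le K\le n$. Suppose a polynomial-time algorithm is a $(K,p)$-solver for all large $m$.*

*Then $O(d^{5/2}n^2/p)$-SIVP can be solved on every $d$-dimensional lattice, with probability $1-o(1)$, in time $(CK)^d$ and polynomial space. Here $C$ is an absolute constant, and $n,p,K$ are evaluated at $m=\lceil d\log^2d\rceil$.*

All known $2^{O(d)}$-time algorithms for polynomial approximation factors use exponential memory. In polynomial space the best known time has been $d^{\Theta(d)}$ since Kannan's algorithm of 1983; see [PS] for the recent bound $d^{d/(4e)+o(d)}$ for the exact shortest vector problem. The following worst-case conjecture is the basis of the work of Albrecht, Lai and Postlethwaite [ALP]; see also [LV].

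**Conjecture ST (space-time hardness).** For no constant $c$ can $d^c$-SIVP be solved in time $2^{O(d)}$ and polynomial space.

**Corollary A.** *Conjecture ST implies the Altschuler–Niles-Weed conjecture. More strongly, it implies that in each of the three ensembles, for every polynomially bounded $n\ge m$, no polynomial-time algorithm achieves constant discrepancy with inverse-polynomial probability.*

*If, for every $c$, polynomial-space algorithms for $d^c$-SIVP need time $d^{\Omega(d)}$, then the same holds for discrepancy $m^\delta$, for some $\delta=\delta(A)>0$.*

This is immediate from Theorem 1. For $n=O(m\log m)$ and constant $p$, hardness of $d^5$-SIVP suffices.

### 1.3 The tight threshold

*Continuous learning with errors* [BRST] is a generalized linear model with a periodic link. In $\mathrm{CLWE}(m,N,\gamma,\beta)$ the secret is $s\sim\mathcal N(0,\gamma^2I_m/m)$, so that $\|s\|\approx\gamma$. We see $N$ independent samples
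$$w_i\sim\mathcal N(0,I_m),\qquad y_i=\langle s,w_i\rangle+\eta_i \bmod 1,\qquad \eta_i\sim\mathcal N(0,\beta^2).$$
To *solve* the problem is to output $\hat s$ with $\|\hat s-s\|\le1/2$.

**Theorem 2.** *There are absolute constants $c,C>0$ with the following property. Let $m\le n$, $1\le\gamma\le n$ and $\beta>0$. Suppose we have a $(K,p)$-solver for $m\times n$ Gaussian matrices, and that*
$$\Delta:=\gamma^2K^2+\beta^2n+\log^2(n/p)\le cn.$$
*Then $\mathrm{CLWE}(m,3n,\gamma,\beta)$ can be solved with probability at least $(1-o(1))p$, using $e^{C\Delta}$ calls to the solver, $e^{C\Delta}$ further time, and polynomial further space.*

The next hypothesis says that CLWE is exponentially hard when the number of samples is far too small for the method of moments.

**Hypothesis P.** For every $A$ there are $A_0\ge1$ and $c_0>0$ such that the following holds. For every constant $\varepsilon>0$ and every $N=N(m)$ with $3m\le N\le3m^A$, no polynomial-space algorithm running in time $e^{c_0m}$ solves $\mathrm{CLWE}(m,N,\gamma,\beta)$ with probability $1/2$ for all large $m$, where
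$$\gamma^2=A_0\log(N/m),\qquad \beta^2=\varepsilon m/N.$$

When $N/m$ is constant, so are $\gamma$ and $\beta$. Section 6 proves the statistical-query analogue of this hypothesis.

The resulting lower bound is tight, by the following algorithm. In view of the announcements above we claim no priority for this bound, but we include a short proof.

**Theorem 3.** *There is an absolute constant $C$ such that, for Gaussian $W$ with $Cm\le n\le m^{O(1)}$, a polynomial-time algorithm achieves $\|Wx\|_\infty\le C\sqrt{m/\log(n/m)}$ with probability $1-o(1)$.*

**Corollary B.** *Assume Hypothesis P.*

1. *For $Cm\le n\le m^A$, the least discrepancy achievable on Gaussian matrices in polynomial time, with probability $2/3$, is $\Theta_A\big(\sqrt{m/\log(n/m)}\big)$.*
2. *There are constants $c_1,C_1>0$ such that, for all small $\kappa$, the SBP is solvable in polynomial time if $\alpha\le c_1\kappa^2\log(1/\kappa)$, and is not if $\alpha\ge C_1\kappa^2\log(1/\kappa)$.*

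Thus the overlap gap threshold of [GKPX1] is, up to a constant factor, the threshold for all efficient algorithms.

Theorems 1–3 are unconditional, and the two corollaries are conditional. Hypothesis P is an average-case assumption formulated here, and we do not derive it from a worst-case one. Hardness in the proportional regime from a worst-case assumption remains open.

### 1.4 Method and conventions

Earlier reductions use the signed sum $Wx$ as one short vector, which is useless once it is longer than a column. We use the fact that every entry of $x$ is *odd*. Running the solver on a chosen subset of the columns produces a balanced integer vector in a *prescribed class modulo 2*. One stored matrix thus supplies exponentially many such vectors.

In Section 3 we use these vectors to round points to a lattice one bit at a time, as in [LSV]. The outer loop, which repeatedly halves the length of polynomially many stored lattice vectors, follows the strategy of [ALP] for a different problem. In Section 4 we use them to predict parities of the integer parts erased by the reduction modulo 1, and then apply the Goldreich–Levin algorithm.

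Algorithms are classical and randomized, and $\|\cdot\|$ is the Euclidean norm. We describe algorithms with exact real arithmetic and sampling. The reductions take $2^{\mathrm{poly}}$ steps, so polynomially many bits of precision make the total error negligible. We assume throughout that $m$ is large.

## 2. A solver gives a parity oracle

Fix a $(K,p)$-solver for $m\times n$ matrices, and let $W$ have $2n$ columns. For $a\in\mathbb F_2^{2n}$ define a random $z(a)\in\{0,\pm1\}^{2n}\cup\{\bot\}$ as follows. If $a$ has exactly $n$ ones, run the solver on the corresponding columns. If its answer has discrepancy at most $K$, pad it with zeros to obtain $z(a)$. In all other cases set $z(a)=\bot$. Each evaluation uses fresh coins.

Whenever $z=z(a)\ne\bot$,
$$z\equiv a\pmod 2,\qquad \|z\|_1=\|z\|^2=n,\qquad \|Wz\|_\infty\le K.\tag{1}$$
Let $q(W)=\Pr[z(a)\ne\bot]$ for uniform $a$. Call $W$ **good** if $q(W)\ge q_0:=p/(2n^{3/2})$.

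**Lemma 4.** *A random $m\times2n$ matrix from the ensemble is good with probability at least $p(1-1/n)$.*

*Proof.* Let $u(W)\in[0,1]$ be the solver's success probability on a uniformly random set of $n$ columns. Then $p\le\mathbb Eu\le\Pr[u\ge p/n]+p/n$. Also $q(W)=\binom{2n}{n}4^{-n}u(W)\ge u(W)/(2\sqrt n)$. ∎

## 3. Proof of Theorem 1

Let $L$ be the input lattice and $\mu\le d\lambda_d$ its covering radius. Write $B(r)$ for the ball of radius $r$ about the origin. Put
$$\ell=\lceil\log_2n\rceil,\qquad h=2^{-\ell},\qquad \varepsilon=\frac p{100n},\qquad \sigma_*=\frac{16d^2\lambda_d}{h\varepsilon}.$$
Since $\ell=O(\log d)$, we have $d\ell\le m$. Let $U_\sigma$ be the uniform distribution on $L\cap B(3\sigma\sqrt d)$. For $\sigma\ge\sigma_*$, we show how polynomially many samples from $U_\sigma$ let us generate any number of exact samples from $U_{\sigma/2}$.

We use a standard counting bound, which follows by tiling space with Voronoi cells:

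> $(*)$ Let $\Lambda$ be a lattice with covering radius $\mu'$. For any set $S$ and shift $t$, the quantity $|S\cap(\Lambda+t)|\det\Lambda$ is at most the volume of the $\mu'$-neighborhood of $S$. It is at least the volume of the set of points at distance more than $\mu'$ from the complement of $S$.

### 3.1 From rounding to exact sampling

A **rounder** of radius $R$ and rate $\rho$ is a randomized map $\mathcal R:\mathbb R^d\to L\cup\{\bot\}$ such that:

- $\|g-\mathcal R(g)\|\le R$ whenever $\mathcal R(g)\ne\bot$;
- $\mathcal R(g+v)$ has the law of $\mathcal R(g)+v$ for every $v\in L$, where $\bot+v=\bot$;
- $\Pr[\mathcal R(g)\ne\bot]\ge\rho$ when $g$ is uniform in a fundamental domain $F$ of $L$.

**Lemma 5.** *Let $r>\mu$. Draw $g$ uniformly from $B(R+r)$, and accept $\mathcal R(g)$ if it lies in $B(r)$. An accepted output is exactly uniform on $L\cap B(r)$. The acceptance probability is at least $\rho\big(\frac{r-\mu}{R+r}\big)^d$.*

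*Proof.* Fix $v\in L\cap B(r)$. Every $g$ that can be rounded to $v$ lies in $B(R+r)$. So the probability of producing $v$, multiplied by $\operatorname{vol}B(R+r)$, equals
$$\int_{\mathbb R^d}\Pr[\mathcal R(g)=v]\,dg=\int_F\sum_{u\in L}\Pr[\mathcal R(g)=v-u]\,dg=\int_F\Pr[\mathcal R(g)\ne\bot]\,dg.$$
This does not depend on $v$ and is at least $\rho\det L$. By $(*)$, $|L\cap B(r)|\det L\ge\operatorname{vol}B(r-\mu)$. ∎

### 3.2 Encoding lattice vectors as random columns

Let $\nu$ be the law of one column. Define a linear map $P:\mathbb R^m\to\mathbb R^d$ as follows. In the Gaussian case, $P$ keeps the first $d$ coordinates. In the two binary cases,
$$(Pw)_j=\sum_{k=1}^{\ell}2^{-k}w_{(j-1)\ell+k}.$$
Partition $\mathbb R^d$ into *cells* $Q=hk+[0,h)^d$ with $k\in\mathbb Z^d$, and let $\pi(Q)=\nu\{w:Pw\in Q\}$. In all three cases,
$$\|Py\|\le\sqrt d\,\|y\|_\infty,\qquad \pi(Q)\le h^d,\qquad \nu\{\|Pw\|>2\sqrt d\}\le e^{-d/2}.\tag{2}$$
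In the Gaussian case the last two bounds hold because the density is at most $1$ and the norm concentrates. In the binary cases the coordinates of $Pw$ are independent, and each is uniform on $2^\ell$ points of $[-1,1]$ spaced at least $h$ apart.

**Lemma 6.** *Let $\sigma\ge\sigma_*$. There is an efficient procedure that takes $v\sim U_\sigma$, accepts with probability at least $2^{-O(d)}$, and then outputs a column $w$ with*
$$\|v-\sigma Pw\|\le\sigma\sqrt d/n.\tag{3}$$
*Conditional on acceptance, the law of $(w,\ v\bmod 2L)$ is within total variation distance $3\varepsilon$ of $\nu\otimes\mathrm{Unif}(L/2L)$.*

*Proof.* Call a cell *central* if it meets $B(2\sqrt d)$. Central cells lie inside $B(3\sqrt d)$, and their total $\pi$-mass is at least $1-e^{-d/2}$.

Let $Q$ be the cell containing $v/\sigma$. Reject unless $Q$ is central. If it is central, accept with probability $\pi(Q)/h^d$, and draw $w$ from $\nu$ conditioned on $Pw\in Q$. Cells have diameter $h\sqrt d\le\sqrt d/n$, which gives (3).

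Apply $(*)$ to $2L$, whose covering radius is $2\mu$. Since $4\mu/(\sigma h)\le\varepsilon/(4d)$, the cube $\sigma Q$ contains $(1\pm\varepsilon)(\sigma h)^d/(2^d\det L)$ points of each coset of $2L$. Hence the probability of accepting with a given central cell $Q$ and a given coset is $(1\pm\varepsilon)\,\pi(Q)\,2^{-d}Z$, where
$$Z=\frac{\sigma^d}{|L\cap B(3\sigma\sqrt d)|\det L}\ge\frac1{\operatorname{vol}B(4\sqrt d)}=2^{-O(d)}.$$
Summing gives the acceptance bound. Normalizing shows that the pair (cell, coset) is within distance $2\varepsilon+e^{-d/2}\le3\varepsilon$ of $\pi\otimes\mathrm{Unif}(L/2L)$. Given this pair, $w$ has the correct conditional law. ∎

A **batch at scale $\sigma$** consists of $2n$ independent accepted pairs $(v_i,w_i)$, written as matrices $V$ and $W$. Call it *spanning* if the $v_i$ span $L/2L$. Call it *useful* if it is spanning and $W$ is good.

A collection of $2n$ uniform vectors fails to span $\mathbb F_2^d$ with probability at most $2^{d-2n}$. By Lemmas 4 and 6, a batch is useful with probability at least
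$$p(1-1/n)-2^{d-2n}-6n\varepsilon\ge p/2.\tag{4}$$

### 3.3 A batch gives a rounder

**Lemma 7.** *A spanning batch at scale $\sigma$ gives a polynomial-time rounder of radius $(K+2)\sigma\sqrt d$ and rate $q(W)^J$, where $J=\lceil\log_2(3d^2)\rceil$.*

*Proof.* Lattice vectors that are independent modulo $2L$ are linearly independent. So the batch contains $d$ independent vectors of length at most $3\sigma\sqrt d$. From $d$ independent lattice vectors of length at most $r$, one can compute in polynomial time a basis with lengths at most $r\sqrt d$ [MG, Lemma 7.1]. Fix such a basis; its vectors have length at most $3\sigma d$.

Given $g$, round its coordinates in this basis down to multiples of $2^{-J}$. This gives $g_J\in2^{-J}L$ with $\|g-g_J\|\le\sigma$. Then, for $j=J,\dots,1$:

1. Choose $a_j\in\mathbb F_2^{2n}$ uniformly among the solutions of $Va_j\equiv2^jg_j\pmod{2L}$.
2. Compute $z_j=z(a_j)$. If $z_j=\bot$, return $\bot$.
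3. Set $g_{j-1}=g_j-2^{-j}Vz_j$.

Since $z_j\equiv a_j\pmod2$, we have $g_{j-1}\in2^{-(j-1)}L$. Return $g_0\in L$. Shifting $g$ by a lattice vector shifts every $g_j$ by that vector and leaves the equations in step 1 unchanged, so the map is equivariant.

*Radius.* By (1), (2) and (3),
$$\|Vz_j\|\le\sigma\|PWz_j\|+\|z_j\|_1\,\sigma\sqrt d/n\le(K+1)\sigma\sqrt d.$$
Summing the geometric series gives $\|g-g_0\|\le(K+2)\sigma\sqrt d$.

*Rate.* Let $g$ be uniform modulo $L$. Then $g_J$ is uniform in $2^{-J}L/L$. Suppose that, given survival so far, $g_j$ is uniform in $2^{-j}L/L$. Then the class of $2^jg_j$ in $L/2L$ is uniform. The map $a\mapsto Va$ is linear and onto $L/2L$, so $a_j$ is uniform in $\mathbb F_2^{2n}$. Step 2 therefore succeeds with probability $q(W)$.

Moreover, $z_j$ depends on $g_j$ only through that class. Given the class and $z_j$, the point $g_j$ is uniform on a coset of $2^{-(j-1)}L/L$. So $g_{j-1}$ is uniform in $2^{-(j-1)}L/L$, and the induction continues. ∎

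### 3.4 The lattice algorithm

Compute an LLL-reduced basis $b_1,\dots,b_d$, which satisfies $\|b_i\|\le2^d\lambda_d$ [LLL]. Put $\sigma_0=\sum_i\|b_i\|$ and $\sigma_t=2^{-t}\sigma_0$. In round $t=0,1,\dots,2d$ we generate $T=\lceil2d/p\rceil$ batches at scale $\sigma_t$. To do so we apply Lemma 5 with $r=3\sigma_t\sqrt d$, followed by Lemma 6.

- In round $0$, the rounder rounds coordinates down in the basis $(b_i)$. It has radius $\sigma_0$ and rate $1$.
- In round $t\ge1$, the rounder picks a uniformly random batch from round $t-1$. It applies Lemma 7 if that batch is spanning, and otherwise returns $\bot$.

Consider a round with $\sigma_t\ge\sigma_*$. If $t=0$, Lemma 5 accepts with probability at least $2^{-d}$. Suppose $t\ge1$ and the previous round produced a useful batch. Then the rounder has rate at least $q_0^J/T=2^{-O(\log^2d)}$. Also
$$r-\mu\ge\sigma_{t-1}\sqrt d,\qquad R+r\le(K+4)\sigma_{t-1}\sqrt d.$$
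In either case, one trial produces a pair $(v,w)$ with probability at least $(C'K)^{-d}$, for an absolute constant $C'$.

Allow $d(C'K)^d$ trials for each pair, and halt if this limit is exceeded. In a round as above, this happens with probability at most $2nTe^{-d}$. The outputs of Lemma 5 are exactly uniform whatever the stored batches are, so no distributional error passes from one round to the next. By (4), the round fails to produce a useful batch with additional probability at most $(1-p/2)^T\le e^{-d}$.

Hence, with probability $1-o(1)$, every round with $\sigma_t\ge\sigma_*$ produces a useful batch. The algorithm need not know $\sigma_*$. It extracts $d$ independent vectors from each spanning batch, and returns the best such set, or the LLL basis if that is better.

If $\sigma_0<\sigma_*$, the LLL basis is short enough. Otherwise, since $\sigma_{2d}\le d2^{-d}\lambda_d<\sigma_*$, some round has $\sigma_*\le\sigma_t<2\sigma_*$. That round yields independent vectors of length at most
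$$6\sigma_*\sqrt d=O(d^{5/2}n^2/p)\,\lambda_d.$$
The total time is at most $(CK)^d$. Apart from counters and the best answer so far, only the batches of two consecutive rounds are stored. ∎

## 4. Proof of Theorem 2

### 4.1 Two tools

The first is Borell's reverse hypercontractive inequality [Bo]. Let $X,Y$ be jointly Gaussian standard vectors with $\mathbb EXY^{\mathsf T}=\rho I$, where $0\le\rho<1$. Then for all measurable sets $S$ and $G$,
$$\Pr[X\in S,\ Y\in G]\ge\big(\Pr[X\in S]\Pr[Y\in G]\big)^{1/(1-\rho)}.\tag{5}$$

The second is the Goldreich–Levin algorithm [GL]. We recall Rackoff's proof to make the space bound visible.

**Lemma 8.** *Let $f:\mathbb F_2^M\to[-1,1]$ be a randomized oracle with $\mathbb E[f(a)(-1)^{\langle a,k\rangle}]\ge\delta>0$ for uniform $a$. Then one can output $k$ with probability at least $\delta^2/(12M)$, using $O(M^2/\delta^2)$ oracle calls, time $\mathrm{poly}(M/\delta)$ and space $\mathrm{poly}(M,\log(1/\delta))$.*

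*Proof.* Let $u=\lceil\log_2(2M/\delta^2+1)\rceil$. Choose uniform $r_1,\dots,r_u\in\mathbb F_2^M$, and guess the $u$ bits $\langle r_l,k\rangle$ at random. If the guesses are right, they determine $\langle r_I,k\rangle$ for every subset sum $r_I=\sum_{l\in I}r_l$. For each coordinate $i$, accumulate
$$\sum_{I\ne\emptyset}f(r_I+\mathbf e_i)(-1)^{\langle r_I,k\rangle}.$$
The terms are pairwise independent and bounded by $1$. Their common mean has sign $(-1)^{k_i}$ and absolute value at least $\delta$. By Chebyshev's inequality, the sum fails to have this sign with probability at most $1/(2M)$. The overall success probability is at least $2^{-u-1}\ge\delta^2/(12M)$. ∎

### 4.2 Recovering one bit of every integer part

Let the columns of $W$ be the first $2n$ vectors $w_i$. The remaining $n$ samples are held out.

With probability $1-e^{-\Omega(n)}$, all singular values of $W$ lie in $[\sqrt n/3,\,3\sqrt n]$. This follows from the standard bounds $\sqrt{2n}\pm(\sqrt m+t)$, which fail with probability at most $2e^{-t^2/2}$. The assumption $\Delta\le cn$ gives $p\ge e^{-\sqrt{cn}}$. So by Lemma 4, with probability at least $(1-o(1))p$, the matrix $W$ is good and satisfies these bounds. Fix such a $W$. We show that the reduction then succeeds with probability $1-o(1)$.

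The vector of labels before reduction modulo 1 is
$$\theta=W^{\mathsf T}s+\eta\sim\mathcal N(0,\Sigma),\qquad \Sigma=\frac{\gamma^2}mW^{\mathsf T}W+\beta^2I.$$
By (1), every output $z\ne\bot$ of the parity oracle satisfies
$$z^{\mathsf T}\Sigma z\le\gamma^2K^2+\beta^2n\le\Delta.\tag{6}$$

For $j\ge0$ write
$$\theta=y^{(j)}+2^jk^{(j)},\qquad y^{(j)}\in[-2^{j-1},2^{j-1})^{2n},\quad k^{(j)}\in\mathbb Z^{2n}.$$
We are given $y^{(0)}$. The vectors $y^{(j)}$ and $k^{(j)}\bmod2$ together determine $y^{(j+1)}$.

**Lemma 9.** *Let $\delta_j=\frac12q_0\exp(-\pi^24^{-j}\Delta)$. There is a set $S_j$ with $\Pr[\theta\in S_j]\le1/n$ such that the following holds. For every $\theta\notin S_j$, given $y^{(j)}$, we can output $k^{(j)}\bmod2$ with probability at least $\delta_j^6/(24n^4)$. This takes $\mathrm{poly}(n/\delta_j)$ time and solver calls, and polynomial space.*

*Proof.* Write $\delta=\delta_j$ and $k=k^{(j)}$. For $t\in\mathbb R^{2n}$ put
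$$F(t)=\mathbb E\big[\mathbf 1\{z(a)\ne\bot\}\cos(\pi2^{-j}\langle z(a),t\rangle)\big],$$
where the expectation is over uniform $a$ and the solver's coins.

*Step 1: $F$ is not too small on average.* Let $t\sim\mathcal N(0,2\Sigma)$. For fixed $z$,
$$\mathbb E\cos(\pi2^{-j}\langle z,t\rangle)=\exp(-\pi^24^{-j}z^{\mathsf T}\Sigma z).$$
Since $W$ is good, (6) gives $\mathbb EF(t)\ge2\delta$. As $F\le1$, the set $G=\{t:F(t)\ge\delta\}$ has probability at least $\delta$.

*Step 2: almost every $\theta$ can be moved into $G$.* The algorithm draws its own independent $\theta'\sim\mathcal N(0,\Sigma)$. Define
$$S_j=\big\{\theta:\ \Pr\nolimits_{\theta'}[\theta+\theta'\in G]<\delta^4/n^3\big\},\qquad \zeta=\Pr[\theta\in S_j].$$
The standard Gaussian vectors $\Sigma^{-1/2}\theta$ and $(2\Sigma)^{-1/2}(\theta+\theta')$ have correlation $\rho=1/\sqrt2$, and $1/(1-\rho)\le4$. By (5),
$$\zeta\,\delta^4/n^3\ \ge\ \Pr[\theta\in S_j,\ \theta+\theta'\in G]\ \ge\ \zeta^4\delta^4.$$
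Hence $\zeta\le1/n$.

*Step 3: on $G$ we can predict parities of $k$.* The algorithm can evaluate
$$f(a)=\mathbf 1\{z(a)\ne\bot\}\cos\big(\pi2^{-j}\langle z(a),\,y^{(j)}+\theta'\rangle\big).$$
Replacing $y^{(j)}$ by $\theta$ adds $\pi\langle z(a),k\rangle$ to the argument of the cosine. Since $z(a)\equiv a\pmod2$, this multiplies the cosine by $(-1)^{\langle a,k\rangle}$. Therefore
$$\mathbb E\big[f(a)(-1)^{\langle a,k\rangle}\big]=F(\theta+\theta').$$
For $\theta\notin S_j$, this is at least $\delta$ with probability at least $\delta^4/n^3$ over $\theta'$. In that case Lemma 8 finds $k\bmod2$ with probability at least $\delta^2/(24n)$. The space is polynomial because $\log(1/\delta)=O(\Delta)=O(n)$. ∎

### 4.3 Recovering the secret

Let $J=\lceil2\log_2n\rceil$. We have $\mathbb E\|\theta\|^2\le9n\gamma^2+2n\beta^2\le11n^3$. By Markov's inequality and Lemma 9, with probability $1-O(J/n)$, both $y^{(J)}=\theta$ and $\theta\notin S_0\cup\dots\cup S_{J-1}$.

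A *run* applies Lemma 9 for $j=0,\dots,J-1$ in turn, with fresh coins, and outputs a candidate $\hat\theta$ for $y^{(J)}$. For $\theta$ as above, a run outputs $\theta$ with probability at least
$$\prod_{j<J}\frac{\delta_j^6}{24n^4}\ \ge\ (p/n)^{O(J)}\exp\Big(-6\pi^2\Delta\sum_{j\ge0}4^{-j}\Big)\ \ge\ e^{-C'\Delta},$$
for an absolute constant $C'$. Perform $\lceil ne^{C'\Delta}\rceil$ runs. With probability at least $1-e^{-n}$, one of them outputs $\theta$.

For each candidate compute $\hat s=(WW^{\mathsf T})^{-1}W\hat\theta$. If $\hat\theta=\theta$, then $\|\hat s-s\|\le3\|\eta\|/\sqrt n$, which is at most $6\beta$ with probability $1-o(1)$. Score each candidate on the held-out samples by
$$\frac1n\sum_{i=2n+1}^{3n}\cos\big(2\pi(y_i-\langle\hat s,w_i\rangle)\big).$$
Given $s$ and the candidates, this is an average of independent bounded terms with mean $\exp(-2\pi^2(\|\hat s-s\|^2+\beta^2))$. Since $\beta^2\le c$, for small $c$ the mean is at least $0.9$ if $\|\hat s-s\|\le6\beta$. It is below $0.01$ if $\|\hat s-s\|>1/2$.

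By Hoeffding's inequality, a score differs from its mean by more than $1/4$ with probability at most $2e^{-n/32}$. If $C'c<1/64$, a union bound covers all candidates. The candidate with the highest score then satisfies $\|\hat s-s\|\le1/2$.

We store only the best candidate so far, so the space is polynomial. The time and the number of calls are $e^{O(\Delta)}$. ∎

The proof uses the discrepancy bound only through $\|Wx\|\le K\sqrt m$, so it also covers the Euclidean version of the problem.

## 5. Proof of Theorem 3

The algorithm starts with all signs $+1$ and flips a few columns that are unusually well aligned with the current error. It works in stages of decreasing size, as in Kim and Roche [KR]. It is not online, because it uses the sum of all the columns from the start.

**Parameters.** Let $r=n/m$ be large and put $\tau=\frac12\sqrt{\log r}\ge2$. A standard Gaussian lies in $[\tau,\tau+1]$ with probability at least $r^{-1/4}$. Put
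$$k_t=2^{-t}\sqrt{nm},\qquad k_*=\frac{256m}{\tau^2},\qquad \lambda_t=\sqrt{2\max\{0,\log(k_*/k_t)\}}.$$
Let $T=O(\log m)$ be the first index with $k_T<m^{1/4}$. Reserve disjoint blocks of $n_t=\lceil2k_tr^{1/4}\rceil$ columns for $t<T$. They fit, since $\sum_tn_t\le4nr^{-1/4}+T\le n$.

**Decoupling.** Let $\bar w_t$ be the mean of the columns in block $t$. Draw an independent $\zeta_t\sim\mathcal N(0,I_m/n_t)$, and for $i$ in the block put $g_i=w_i-\bar w_t+\zeta_t$. The residuals of a Gaussian sample are independent of its mean. So the $g_i$ are independent standard Gaussian vectors, independent of all the block means. Moreover,
$$w_i=g_i+\xi_t,\qquad \xi_t=\bar w_t-\zeta_t\sim\mathcal N(0,2I_m/n_t).$$

**Invariant.** Before stage $t$, the signed sum is $a_t+u_t$, where
$$\|u_t\|\le\tau k_t,\qquad \|a_t\|_\infty\le\sum_{j<t}4\lambda_j\sqrt{k_j}.$$
Both vectors depend only on the block means, the unreserved columns, and the $g_i$ of earlier blocks. (Note that $\zeta_j$ is the mean of the $g_i$ in block $j$.) Initially $a_0=0$ and $u_0=\sum_iw_i$, and $\|u_0\|\le2\sqrt{nm}\le\tau k_0$ with probability $1-o(1)$.

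**Stage $t$.** Let $\hat u$ be a unit vector with $u_t=\|u_t\|\hat u$. Scan block $t$ and flip each column with $\langle g_i,\hat u\rangle\in[\tau,\tau+1]$. Stop once the flipped set $H$ satisfies $2\sum_{i\in H}\langle g_i,\hat u\rangle\ge\|u_t\|$. This needs at most $k_t$ flips. By the Chernoff bound, enough eligible columns exist except with probability $e^{-k_t/4}$.

Let $g_i^\perp$ be the component of $g_i$ orthogonal to $\hat u$. The new signed sum is
$$a_t+b\hat u-2\sum_{i\in H}g_i^\perp-2|H|\xi_t,\qquad |b|\le2(\tau+1).\tag{7}$$

Suppose $X$ is a centered Gaussian vector in $\mathbb R^m$ with covariance at most $4kI$, and $\lambda\ge0$. Then, except with probability $e^{-(\log m)^2/2}$,
$$\operatorname{dist}\big(X,[-2\lambda\sqrt k,2\lambda\sqrt k]^m\big)\le2\sqrt k\big(\sqrt m\,e^{-\lambda^2/4}+\log m\big).\tag{8}$$
This follows from the bound $\mathbb E(|Z|-\lambda)_+^2\le e^{-\lambda^2/2}$ for standard Gaussian $Z$, and Gaussian concentration for the 1-Lipschitz distance function.

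Apply (8) twice, with $k=k_t$ and $\lambda=\lambda_t$.

- Given the past and the components along $\hat u$, the vector $2\sum_{i\in H}g_i^\perp$ is centered Gaussian with covariance at most $4k_tI$.
- The vector $2k_t\xi_t$ has covariance $(8k_t^2/n_t)I\preceq4k_tI$. Scaling it by $|H|/k_t\le1$ can only reduce its distance to the cube.

Split each of the last two terms of (7) into its projection onto the cube and a remainder. Add the projections to $a_t$ to obtain $a_{t+1}$. Let $u_{t+1}$ be $b\hat u$ plus the remainders. Then
$$\|u_{t+1}\|\le4\sqrt{k_tm}\,e^{-\lambda_t^2/4}+\big(4\sqrt{k_t}\log m+2\tau+2\big)\le\frac{\tau k_t}4+\frac{\tau k_t}4=\tau k_{t+1}.$$
The first term is bounded by the choice of $\lambda_t$, and the second because $k_t\ge m^{1/4}$. So the invariant is maintained.

**Conclusion.** The failure probabilities sum to $o(1)$. Since the $k_t$ decrease geometrically and $\tau^2=O(\log m)$, the final discrepancy is at most
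$$\sum_{t:\,k_t<k_*}4\sqrt{2k_t\log(k_*/k_t)}+\tau m^{1/4}=O(\sqrt{k_*})=O\big(\sqrt{m/\log r}\big).\qquad∎$$

## 6. The threshold, and evidence for Hypothesis P

**Proof of Corollary B.** The upper bounds come from Theorem 3. For the lower bound, suppose a polynomial-time algorithm achieves $K=\sqrt{\varepsilon m/\log(3n/m)}$ with probability $2/3$. Apply Theorem 2 with $N=3n$ and with $\gamma,\beta$ as in Hypothesis P. Then
$$\Delta\le(A_0+1)\varepsilon m+O(\log^2m).$$
For a small enough constant $\varepsilon$, this solves CLWE with probability above $1/2$, in time $e^{c_0m}$ and polynomial space. That contradicts the hypothesis and proves part 1.

For part 2, take $A=2$. For $\alpha\le1$, the argument just given shows that the SBP is hard when $\kappa^2\le\varepsilon\alpha/(2\log(3/\alpha))$. For small $\alpha$, Theorem 3 shows that it is easy when $\kappa^2\ge2C^2\alpha/\log(1/\alpha)$. Solving these inequalities for $\alpha$ gives the claim. For $\alpha>1$ and small $\kappa$, solutions do not exist with high probability. ∎

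**Weaker hypotheses.** Hypothesis P restricts memory because, with exponential memory, algorithms like that of Kirchner and Fouque [KF] can be expected to save a $\log\log$ factor in the exponent. Little depends on this choice. Suppose only that, for some constant $B$ and all large ratios $N/m$, CLWE with $\gamma^2=A_0\log(N/m)$ and $\beta=m/N$ needs time $\exp(m/\log^B(N/m))$. Then Theorem 2 excludes $K=c\sqrt{m/\log^{B+1}(n/m)}$ for a small constant $c$. The SBP threshold is then still $\kappa^2$ up to a power of $\log(1/\kappa)$.

**Statistical queries.** The following is a version, for our parameters, of the statistical-query bounds in [DKS, BRST]. Let $\mathbb E_s$ denote expectation over one sample $(w,y)$ with secret $s$. Let $\mathbb E_{\mathrm{null}}$ denote expectation when $y$ is uniform and independent of $w$.

**Proposition 10.** *Let $\gamma\ge1$ and $\tau\ge3e^{-\pi^2\gamma^2}$. For every function $\phi(w,y)$ with $|\phi|\le1$,*
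$$\Pr_s\big[\,|\mathbb E_s\phi-\mathbb E_{\mathrm{null}}\phi|>\tau\,\big]\le\frac{3e^{-m/32}}{\tau\sqrt\beta}.$$

*Proof.* The likelihood ratio is $L_s=\sum_{k\in\mathbb Z}e^{-2\pi^2k^2\beta^2}e^{2\pi ik(y-\langle s,w\rangle)}$. Hence
$$\chi(s,s'):=\mathbb E_{\mathrm{null}}(L_s-1)(L_{s'}-1)=\sum_{k\ne0}e^{-4\pi^2k^2\beta^2-2\pi^2k^2\|s-s'\|^2}.$$
This is always at most $1/\beta$. If $\|s-s'\|\ge\gamma$, it is at most $3e^{-2\pi^2\gamma^2}\le\tau^2/3$. For independent secrets, $\Pr[\|s-s'\|<\gamma]=\Pr[\chi^2_m<m/2]\le e^{-m/16}$.

Let $S=\{s:\mathbb E_s\phi-\mathbb E_{\mathrm{null}}\phi>\tau\}$ have probability $\zeta$. By Cauchy–Schwarz,
$$\zeta^2\tau^2\le\mathbb E\big[\mathbf 1_S(s)\mathbf 1_S(s')\chi(s,s')\big]\le\zeta^2\tau^2/3+e^{-m/16}/\beta.$$
Solve for $\zeta$, and apply the same argument to $-\phi$. ∎

Suppose an algorithm makes $o(\tau\sqrt\beta\,e^{m/32})$ queries of tolerance $\tau$. By a union bound, with probability $1-o(1)$ the null expectations are valid answers to all of them. These answers do not depend on $s$, so the algorithm fails. For the parameters of Hypothesis P, this gives an $e^{\Omega(m)}$ query lower bound, with an absolute constant in the exponent, at every tolerance $\tau\ge3(m/N)^9$.
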